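\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\hmu}{\hat{\mu}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\CF}{\operatorname{CF}}
\newcommand{\Hh}{\operatorname{H}}

\begin{document}

\title[Growth of Closed Reeb Orbits]{On the Growth of Closed Reeb Orbits on Prequantization Bundles}
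\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Reeb flow on a prequantization circle bundle over a closed symplectically aspherical manifold has at least $\mathrm{const}\cdot T^{3/2}/\log T$ geometrically distinct closed orbits of period at most $T$, for large $T$. Nothing is assumed about degeneracy of the flow or about the fundamental group. Thus the contact Conley conjecture holds for all such bundles, with superlinear growth. Under a generic parity condition, automatic for non-degenerate flows in dimension three, the bound improves to $T^2/\log T$. The same bounds hold for Hamiltonian diffeomorphisms of closed symplectically aspherical manifolds. The proof combines Smith theory with the continuity of filtered Floer homology in the order of iteration.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the number of closed Reeb orbits on a prequantization $S^1$-bundle $M$ over a closed symplectically aspherical manifold $B$. Let $P_\alpha(T)$ be the number of geometrically distinct closed orbits of a contact form $\alpha$ which have period at most $T$ and contractible projection to $B$. Our main result, Theorem \ref{thm:main}, is that
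\begin{equation}\label{eq:main}
P_\alpha(T)\geq \kappa\,\frac{T^{3/2}}{\log T}\qquad\text{for some $\kappa>0$ and all large $T$,}
\end{equation}
for \emph{every} form $\alpha$ supporting the standard contact structure. Under a generic condition on the orbits homotopic to the fiber, the exponent $3/2$ can be replaced by $2$; see Theorem \ref{thm:quad}. Both bounds also hold for Hamiltonian diffeomorphisms of closed symplectically aspherical manifolds; see Theorem \ref{thm:ham}.

The assertion that $P_\alpha$ is unbounded is the contact Conley conjecture. Ginzburg, G\"urel and Macarini \cite{GGM15,GGM18} established it by means of contact homology when $B$ is a $K(\pi,1)$ and the first Chern class of the contact structure is atoroidal. Ginzburg and Shon \cite{GS} gave a Floer theoretic proof for symplectically aspherical $B$ under two hypotheses: $\pi_1(B)$ has no torsion, and no orbit in the class of the fiber is a symplectically degenerate maximum (SDM). We need neither hypothesis.

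The growth obtained in these papers is that of the primes, $T/\log T$, because the method produces one new orbit for each prime. As far as we know, this has also been the best general bound for Hamiltonian diffeomorphisms in dimensions above two. Albach, Hryniewicz and Oancea \cite[Problem 2]{AHO} ask whether, for Hamiltonian diffeomorphisms of tori and other aspherical manifolds, the growth exponent is always at least $2$, the value suggested by integrable examples. We obtain this exponent under the generic condition. Without it we reach only $3/2$, and the question remains open; see Remark \ref{rmk:limit}.

To get many orbits for one prime $p$, we start with a homologically essential orbit of mean index $\theta\neq0$. Smith theory shows that a scarcity of $p$-periodic orbits forces a Floer homology class over $\F_p$, of degree close to $p\theta$, in an action window of length proportional to $p$. Now the filtered Floer homology varies Lipschitz continuously with the order of iteration, and this variation \emph{preserves the degree}. Hence the classes forced by many different primes coexist, and they need many orbits to carry them. If the orbit provided by the total homology has zero mean index, it is an SDM, and we show that it generates an essential orbit of non-zero mean index.

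Several ingredients come from earlier work. The $\Z_p$-equivariant Floer complex is due to Seidel \cite{Se} and Shelukhin--Zhao \cite{ShZ}. Smith theory was applied to periodic orbits by Shelukhin \cite{Sh}, following the persistence viewpoint of \cite{PS}; see also \cite{CGG} for Reeb flows. The idea of comparing nearby prime iterations is G\"urel's, \cite{Gu}. Our treatment of an SDM adapts the arguments of Hingston, Ginzburg and Hein \cite{Hi,Gi,He}, and positivity of intersections with the zero section is used as in \cite{GS}.

Section \ref{sec:prelim} collects the Floer theory we use. The growth estimates are proved in Section \ref{sec:growth}, and Section \ref{sec:sdm} deals with SDMs. In Section \ref{sec:prequant} we encode a Reeb flow by a compactly supported Hamiltonian diffeomorphism. The main theorems are stated, compared with earlier results and proved in Section \ref{sec:CCC}.

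\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}\label{sec:conv}

Throughout, $(B^{2m},\sigma)$ is closed and connected, $m\geq1$, and both $[\sigma]$ and $c_1(TB)$ vanish on $\pi_2(B)$. Let $\pi\colon M\to B$ be a principal $\R/\Z$-bundle with a connection form $\alpha_0$ such that $d\alpha_0=\pi^*\sigma$. The class $\ff$ of the fiber is central in $\pi_1(M)$ and generates the kernel of $\pi_1(M)\to\pi_1(B)$. It has infinite order since $\sigma$ is aspherical.

We work on a symplectic manifold $(V^{2n},\omega)$ of one of two types:
\begin{itemize}
\item $V$ is closed, connected and symplectically aspherical; or
\item $V=M\times(\rho_0,\infty)$ with $\rho_0>0$ and $\omega=d(\rho\alpha_0)$, so that $n=m+1$.
\end{itemize}
Hamiltonians are periodic in time. In the second case they are required to depend on time alone near each of the two ends. We denote by $G^{\#k}$ a one-periodic Hamiltonian $G$ viewed as $k$-periodic. \emph{Periodic orbits of Hamiltonians are contractible in $V$ unless stated otherwise.}

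Signs are as in \cite{GS}. Thus $i_{X_G}\omega=-dG$, and the action $\CA$ of an orbit is the area of a capping minus $\int G\,dt$. The Conley--Zehnder index $\mu$ of a small non-degenerate minimum is $n$. Increasing homotopies induce filtration preserving maps.

Let $e(G)$ be the larger of the actions of the constant orbits at the two ends, with $e(G)=-\infty$ for closed $V$. A \emph{window} is an open interval whose end points lie outside the action spectrum and, for open $V$, above $e(G)$. Recall that the spectrum is closed and has measure zero.

The mean index $\Delta$ is continuous and homogeneous under iteration. If an orbit $x$ splits under a small non-degenerate perturbation, then every resulting orbit $x'$ satisfies
\begin{equation}\label{eq:index}
|\mu(x')-\Delta(x)|\leq n .
\end{equation}
The inequality is strict unless $x$ is \emph{totally degenerate}, i.e., all its Floquet multipliers are equal to $1$; see \cite{Lo,SZ}.

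A closed Reeb orbit will give rise to a circle of periodic orbits, and we treat points and circles together. An \emph{elementary set} is an isolated set $\Gamma$ of one-periodic orbits such that:
\begin{itemize}
\item the initial conditions form a point or, if $n\geq2$, an embedded circle;
\item the Floquet multipliers are constant along $\Gamma$;
\item there is a periodic family of symplectic embeddings $\ell_t\colon U\to V$ of an open subset of the flat torus $\T^{2n}$ with $z(t)\in\ell_t(U)$ for all $z\in\Gamma$.
\end{itemize}
A single isolated orbit is elementary. The numbers $\CA(\Gamma)$ and $\Delta(\Gamma)$ are well defined. We write $\Gamma^k$ for the set of $k$th iterates.

\subsection{Filtered, local and equivariant Floer homology}\label{sec:floer}

For open $V$ we have to keep Floer trajectories away from the ends. Collapse the fibers of $M\times\{\rho_0\}$. This embeds $V$ as the complement of $B$ in the prequantization line bundle $E$, which is symplectically aspherical. We use almost complex structures which are cylindrical at infinity, and which near $B$ are fixed and make $B$ a complex submanifold.

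\begin{Lemma}\label{lem:compact}
Floer trajectories in $V$ connecting orbits with actions in a window $(a,b)$ stay in a compact subset of $V$. The same is true for increasing homotopies, and for compact families of such data.
\end{Lemma}

\begin{proof}
Near both ends the trajectories are holomorphic, so at infinity the maximum principle applies. Assume that $u_j(s_j,t_j)$ converges to a point of $B$. There is no bubbling in $E$. Hence, after translations in $s$, a subsequence converges in $C^\infty_{loc}$ to a finite energy solution $u$ in $E$ meeting $B$. The action along $u$ takes values in $[a,b]$.

If $u$ were contained in $B$, it would be holomorphic and hence constant. Its action would then be at most $e(G)<a$. Thus $u$ has an isolated, and hence positive, intersection with $B$. Then $u_j$ meets $B$ for large $j$, a contradiction.
\end{proof}

As a consequence, the filtered homology $\HF^I(G)$ is defined for every window $I$, as usual through a small non-degenerate perturbation. The coefficients will be $\Q$, $\F_p$ or the local system $\Lambda=\Z[\pi_1(V)]$. In the last case the generators are the lifts of the orbits to the universal cover. We use the following standard properties; see, e.g., \cite{BPS,Gi,GG}.

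\begin{itemize}
\item[(F1)] Raising the end points of a window induces the \emph{natural maps}. Cutting a window in two gives a long exact sequence. By \eqref{eq:index}, if $\HF^I_d(G)\neq0$, then some orbit with action in $I$ has $|\Delta-d|\leq n$.

\item[(F2)] If $|G_t-G'_t|\leq c(t)$ and $c=\int c(t)\,dt$, then the natural map $\HF^{I-c}(G')\to\HF^{I+c}(G')$ factors through $\HF^I(G)$ by continuation maps.

\item[(F3)] A trajectory of small energy with one end near an elementary set $\Gamma$ stays near $\Gamma$. Thus the orbits into which $\Gamma$ splits generate a local complex $\CF(\Gamma)$, which is a direct summand of $\CF^I(G)$ for any short window $I\ni\CA(\Gamma)$. Its homology $\HF(\Gamma)$ does not change under deformations keeping $\Gamma$ uniformly isolated. If the orbits with action in $I$ form finitely many elementary sets and $\HF_d^I(G)\neq0$, then $\HF_d(\Gamma)\neq0$ for one of them.
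\end{itemize}

Set $L=\int_0^1\max|G_t|\,dt$. Reparametrize time so that $G$ vanishes near integer times. For $k<k'$ we can then view $G^{\#k}$ as the $k'$-periodic Hamiltonian which is $G$ on $[0,k]$ and $0$ on $[k,k']$. By (F2), with $c=L(k'-k)$, the natural map factors as
\begin{equation}\label{eq:period}
\HF_d^{I-c}\big(G^{\#k'}\big)\to\HF_d^{I}\big(G^{\#k}\big)\to\HF_d^{I+c}\big(G^{\#k'}\big).
\end{equation}

Next, let $p$ be an odd prime. The group $\Z_p$ acts on $p$-periodic orbits by time shifts. Take a one-periodic perturbation of $G$ whose $p$-periodic orbits in $I$ are non-degenerate. The equivariant complex of \cite{Se,ShZ} is obtained by coupling the Floer equation, through the almost complex structure, to an invariant Morse flow on $S^\infty$. We use its homological version, which is defined over $\Z$. It has the form
\begin{equation}\label{eq:equiv}
\CF^I\big(G^{\#p}\big)\otimes\langle e_0,e_1,\ldots\rangle,\qquad
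\p(y\otimes e_i)=\p y\otimes e_i+\sum_{j\geq1}\p_{ij}y\otimes e_{i-j},
\end{equation}
where $\deg e_i=i$. The map $\p_{ij}$ raises $\mu$ by $j-1$ and does not increase the action. The action preserving part of the differential is that of the Borel construction of the $\Z_p$-set of generators.

Equivariant continuation maps and the chain homotopies between them have a similar form, and none of their components lowers $\mu$. The factorization in (F2) holds equivariantly up to such a homotopy. The splitting in (F3) also holds, and gives the local groups $\HF^{\Z_p}(\Gamma^p)$.

\section{Non-zero mean index and its consequences}\label{sec:growth}

\subsection{Prime iterations of an elementary set}

Call an odd prime $p$ \emph{admissible} for $\Gamma$ if no Floquet multiplier other than $1$ is a $p$th root of unity. Let $C_*(\Z_p)$ be the standard complex with generators $e_i$, where $\p e_{2i}=pe_{2i-1}$ and $\p e_{2i+1}=0$. The next lemma is an equivariant form of the persistence theorem of \cite{GG}; cf.\ \cite{CG,ShZ}. Since we need it for circles, we give a proof.

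\begin{Lemma}\label{lem:local}
Let $p$ be admissible for an elementary set $\Gamma$. Then $\Gamma^p$ is isolated and, up to one and the same even shift of degree,
$$
\HF(\Gamma^p)\cong\HF(\Gamma),\qquad
\HF^{\Z_p}(\Gamma^p)\cong \Hh\big(\CF(\Gamma)\otimes C_*(\Z_p)\big).
$$
If $\Gamma$ is totally degenerate, the shift is $(p-1)\Delta(\Gamma)$.
\end{Lemma}

\begin{proof}
By means of $\ell_t$, we may work with a one-periodic Hamiltonian $H$ on $U\subset\T^{2n}$ and a constant complex structure $J$. Let $\CN$ be the space of $p$-periodic functions $v$ with values in $\R^{2n}$ such that $\sum_{j=1}^p v(t+j)=0$. It is the $L^2$-orthogonal complement of the one-periodic functions.

For $z\in\Gamma$, the operator $A_z=-J\p_t+\nabla^2H_t(z(t))$ preserves $\CN$. By admissibility, its kernel consists of one-periodic functions. Hence $\|A_zv\|\geq2\eps\|v\|$ on $\CN$, with $\eps>0$ independent of $z$.

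Let $S(s,t)$ be symmetric matrices with $|\p_sS|\leq\eps^2$, such that each $S(s,\cdot)$ is $\eps$-close to $\nabla^2H_t(z(t))$ for some $z\in\Gamma$. We claim that
\begin{equation}\label{eq:lin}
\pm\p_sv=-J\p_tv+Sv,\qquad v(s,\cdot)\in\CN,
\end{equation}
has no non-zero bounded solutions. Indeed,
$$
\frac12\frac{d^2}{ds^2}\|v\|^2=2\|\p_sv\|^2\pm\langle(\p_sS)v,v\rangle\geq\eps^2\|v\|^2,
$$
and a bounded convex function is constant.

Let $H'$ be a $C^\infty$-small one-periodic perturbation of $H$. Let $u$ be a $p$-periodic orbit of $H'$ near $\Gamma^p$, or a Floer trajectory connecting two such orbits. Its energy is small. Hence $\p_su$ is uniformly small, and every loop $u(s,\cdot)$ is close to $\Gamma^p$. The difference $v=u(s,t+1)-u(s,t)$ then solves an equation of the form \eqref{eq:lin}. Thus $u$ is one-periodic. Taking $H'=H$, we see that $\Gamma^p$ is isolated.

Now choose $H'$ so that the one-periodic problem is regular, \cite{FHS}. The $p$-periodic linearized operator along $u$ is the sum of the one-periodic operator and its restriction to $\CN$. The latter is invertible, by the claim applied to it and to its adjoint. Hence the $p$-periodic problem is regular and has the same solutions.

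As $p$ is odd, $\CN$ is a sum of complex representations of $\Z_p$, and the operators on $\CN$ are complex linear. They are therefore canonically oriented, compatibly with gluing, and contribute an even shift of the index. The shift is constant because $\Gamma$ is connected. In the totally degenerate case it equals $(p-1)\Delta(\Gamma)$ by Bott's iteration formula, \cite{Lo}.

Finally, the same $J$, independent of the point of $S^\infty$, is regular for the equivariant problem. The equations then decouple. Every generator is fixed by $\Z_p$, which acts trivially on the orientation lines since $p$ is odd. Thus \eqref{eq:equiv} is the tensor product complex.
\end{proof}

\subsection{Gaps and blocks}\label{sec:blocks}

Fix $G$ and a compact interval $\CI\subset(e(G),\infty)$. Assume that the one-periodic orbits with action in $\CI$ form finitely many elementary sets $\Gamma_i$.

The one-periodic orbits of $G$, contractible or not, represent only finitely many free homotopy classes. Hence every large prime $p$ has two properties. It is admissible for all $\Gamma_i$, and no non-contractible one-periodic orbit has a contractible $p$th iterate. For such $p$, the group $\Z_p$ acts freely on the orbits with action in $p\CI$ outside the sets $\Gamma_i^p$.

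Call an integer $d$ a \emph{gap} if $|d-\Delta(y)|>n$ for all $p$-periodic orbits $y$ with action in $p\CI$. Let $I\subset p\CI$ be a window. By \eqref{eq:index}, after a small perturbation no generator has index $d$. The differential \eqref{eq:equiv} lowers $\mu$ by at most one, so the elements $y\otimes e_i$ with $\mu(y)>d$ span a subcomplex.

Thus, for two gaps $d_-<d_+$, the elements with $d_-<\mu(y)<d_+$ span a subquotient complex. We call it the \emph{block} $\CB^I$. Natural maps, continuation maps and their homotopies descend to blocks, provided that $d_\pm$ are gaps for all the complexes involved.

\begin{Lemma}\label{lem:block}
In all sufficiently high degrees, the following holds.
\begin{itemize}
\item[(i)] If $I$ contains none of the numbers $p\CA(\Gamma_i)$, then $\Hh(\CB^I)=0$.
\item[(ii)] If $I$ contains exactly one of these numbers, then $\Hh(\CB^I)$ is the direct sum of the groups $\HF^{\Z_p}(\Gamma_i^p)$ with $p\CA(\Gamma_i)\in I$ and $d_-<p\Delta(\Gamma_i)<d_+$.
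\end{itemize}
Furthermore, if $\HF^I_d(G^{\#p})=0$ for all $d\in(d_-,d_+)$, then $\Hh(\CB^I)=0$ in every degree.
\end{Lemma}

\begin{proof}
Filter the block by the action. A free $\Z_p$-orbit of a generator $y$ contributes homology to the associated graded complex only in the degree $\mu(y)<d_+$. This proves (i).

In (ii), by (i) and the exact sequences, we may shrink $I$ to a short window. Then the local complexes of the sets $\Gamma_i^p$ split off, and the remaining generators are free.

For the last assertion, filter the block by the subscript of $e_i$. Every graded piece is the direct summand of $\CF^I(G^{\#p})$ lying in the degrees between $d_-$ and $d_+$, which is acyclic.
\end{proof}

\subsection{Growth}

\begin{Proposition}\label{prop:growth}
Let $\CI=[c-3\eps,c+3\eps]$ be as in Section \ref{sec:blocks}, and let all $\Gamma_i$ have action $c$. Assume that one of them, $\Gamma$, satisfies
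$$
\HF(\Gamma;\Q)\neq0\quad\text{and}\quad\theta:=\Delta(\Gamma)\neq0.
$$
Let $\nu(p)\leq\infty$ be the number of distinct pairs $(\CA(y),\Delta(y))$, where $y$ ranges over the $p$-periodic orbits with action in $p\CI$. Then there are $\eta\in(0,1)$ and $\kappa>0$ such that, for all large $K$, at least half of the primes in $[K,(1+\eta)K]$ satisfy $\nu(p)>\kappa\sqrt K$.
\end{Proposition}

\begin{proof}
Adding a constant to $G$, we may assume that $c=0$. Pick $\eta\in(0,1)$ with $L\eta<\eps$, where $L$ is as in \eqref{eq:period}. Let $D\geq2$, and let $p_1<\dots<p_r$ be the primes in $[K,(1+\eta)K]$ with $\nu(p)\leq D$. Our goal is to bound $r$.

\medskip\noindent\textbf{Step 1.} \emph{For $p=p_j$ and every window $I\subset p\CI$ containing $0$, there is a degree $d$ such that}
\begin{equation}\label{eq:smith}
\HF^I_d\big(G^{\#p};\F_p\big)\neq0\quad\text{and}\quad|d-p\theta|\leq(2n+1)D+1 .
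\end{equation}
Indeed, at most $(2n+1)D$ integers fail to be gaps. Hence there are gaps $d_-<p\theta<d_+$ within distance $(2n+1)D+1$ of $p\theta$.

By the universal coefficient theorem, $\HF(\Gamma;\F_p)\neq0$. By Lemma \ref{lem:local}, $\HF^{\Z_p}(\Gamma^p;\F_p)$ is then non-zero in arbitrarily high degrees. Now Lemma \ref{lem:block}(ii) gives $\Hh(\CB^I)\neq0$, and the last assertion of that lemma gives \eqref{eq:smith}.

\medskip\noindent\textbf{Step 2.} We now choose one window for all the primes. For $j\geq2$, set $c_j=L(p_j-p_{j-1})$, so that $\sum c_j<\eps K$. Let $t\in(\eps K,2\eps K)$. Say that a pair $(\CA,\Delta)$ counted by $\nu(p_j)$, $j\geq2$, is \emph{close to $t$} if
$$
\big|\,|\CA|-t\,\big|\leq c_j .
$$
The average over $t$ of the total number of close pairs is at most
$$
\frac{1}{\eps K}\sum_{j\geq2}2c_jD\leq2D .
$$
Fix $t$ with at most $2D$ close pairs, and such that the end points of $I=(-t,t)$ and of all $I\pm c_j$ avoid the spectra of the $G^{\#p_i}$. These windows are contained in $K\CI$.

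Let $Y$ consist of the mean indices of the close pairs and of all the pairs counted by $\nu(p_1)$. Then $|Y|\leq3D$.

\medskip\noindent\textbf{Step 3.} \emph{Let $\F$ be any field. If $\HF^I_d(G^{\#p_j};\F)\neq0$ for some $j$, then $d$ is within distance $n+1$ of $Y$.}

Take the smallest such $j$. For $j=1$ the claim follows from (F1). Let $j\geq2$, and suppose that no close pair has $|\Delta-d|\leq n+1$. By (F1), both natural maps
$$
\HF_d^{I-c_j}\big(G^{\#p_j};\F\big)\to\HF_d^{I}\big(G^{\#p_j};\F\big)\to\HF_d^{I+c_j}\big(G^{\#p_j};\F\big)
$$
are isomorphisms. By \eqref{eq:period}, their composition factors through $\HF^I_d(G^{\#p_{j-1}};\F)=0$. This is a contradiction.

\medskip\noindent\textbf{Step 4.} The set $Y$ does not depend on the field. By Steps 1 and 3, every number $p_j\theta$ is within distance $(2n+1)D+n+2$ of $Y$. Since $\theta\neq0$, the primes $p_j$ are covered by at most $3D$ intervals of length $CD$, where $C\geq1$ depends only on $n$ and $\theta$.

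By the Brun--Titchmarsh inequality, an interval $(x,x+y]$ with $x>0$ and $y>1$ contains at most $2y/\log y$ primes; see \cite{MV}. Hence
$$
r\leq 6CD^2/\log D .
$$
For $D=\kappa\sqrt K$ and large $K$ this is at most $13C\kappa^2K/\log K$. The number of primes in $[K,(1+\eta)K]$ is asymptotic to $\eta K/\log K$. Thus any $\kappa$ with $13C\kappa^2<\eta/2$ will do.
\end{proof}

When parity excludes cancellations, a single prime already gives a linear number of orbits.

\begin{Proposition}\label{prop:linear}
Let $\CI=[-a-c,a+c]$ be as in Section \ref{sec:blocks}, and assume the following.
\begin{itemize}
\item[(i)] There is a Hamiltonian $G_0$ with $\max|G-G_0|<c$ such that, for every $k$, all $k$-periodic orbits of $G_0$ with action in $[-ka,ka]$ have zero mean index.
\item[(ii)] One of the sets $\Gamma_i$, say $\Gamma$, has $|\CA(\Gamma)|<a-c$ and $\theta:=\Delta(\Gamma)\neq0$.
\item[(iii)] Whenever $\Delta(\Gamma_i)=\theta$, the group $\HF(\Gamma_i;\Lambda)$ is non-zero, free abelian and concentrated in one degree. The parity of this degree is independent of $i$.
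\end{itemize}
Then there is $\kappa>0$ such that, for every large prime $p$, the mean index takes at least $\kappa p$ values on the $p$-periodic orbits with action in $p\CI$.
\end{Proposition}

\begin{proof}
Pick $\eta\in(0,|\theta|/2)$ so that $\theta$ is the only value $\Delta(\Gamma_i)$ in $[\theta-\eta,\theta+\eta]$. Let $(2n+1)\kappa<\eta$. If the assertion fails for a large $p$, then there are gaps $d_-<p\theta<d_+$ within distance $\eta p$ of $p\theta$. We use the corresponding blocks, with coefficients in $\Lambda$.

Let $I$ be a generic window slightly smaller than $(-pa,pa)$. After a small perturbation, the generators of $\CF^I(G_0^{\#p})$ have $|\mu|\leq n$. Thus $d_\pm$ are gaps for this complex too, and its block is zero. By the equivariant version of (F2), the natural map
\begin{equation}\label{eq:zero}
\Hh\big(\CB^{I-pc}\big)\to\Hh\big(\CB^{I+pc}\big)
\end{equation}
vanishes.

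On the other hand, for a non-zero free abelian group $A$, the homology of $A\otimes C_*(\Z_p)$ in positive degrees is $A/pA\neq0$ in odd degrees and zero in even degrees. By (iii) and Lemmas \ref{lem:local} and \ref{lem:block}, in high degrees the homology of the blocks for all windows is therefore supported in one parity. Hence all connecting maps vanish in high degrees.

Set $I'=(I-pc)\cap(I+pc)$. In high degrees, \eqref{eq:zero} is then a surjection onto $\Hh(\CB^{I'})$ followed by an injection. Since $I'$ contains $p\CA(\Gamma)$, this group is non-zero in arbitrarily high degrees. This is a contradiction.
\end{proof}

\section{Symplectically degenerate maxima}\label{sec:sdm}

An elementary set $\Gamma$ with $\Delta(\Gamma)=0$ and $\HF_n(\Gamma;\Q)\neq0$ will be called an SDM. With our signs, the model is a degenerate maximum of the action, i.e., a minimum of the Hamiltonian. For a point, the next result goes back to \cite{Gi,Hi}, and its localized proof to \cite{He}. A contact homology counterpart for Reeb orbits is in \cite{GHHM}.

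\begin{Proposition}\label{prop:sdm}
Let $\Gamma$ be an SDM of $G$ with action $c>e(G)$. Let $k$ be sufficiently large. Assume that the $k$-periodic orbits with action in $[kc-1,kc+1]$ form finitely many elementary sets, with $\Gamma^k$ among them. Then one of these sets, $\Gamma'$, has $\HF_{n+1}(\Gamma';\Q)\neq0$. In particular, $1\leq\Delta(\Gamma')\leq2n+1$.
\end{Proposition}

We will use the following observation, in the spirit of \cite{KL}.

\begin{Lemma}\label{lem:const}
Let $H_-\leq H_+$ be equal along a common non-degenerate orbit $x$, which has the same index for both. Then the continuation map of the linear homotopy sends $x$ to $\pm x$ plus terms of strictly smaller action.
\end{Lemma}

\begin{proof}
A solution from $x$ to an orbit of the same action has zero energy, and hence is $u(s,t)=x(t)$. The linearized equation along $u$ is the Floer equation of an increasing homotopy of quadratic Hamiltonians. By the same energy estimate, it has no non-zero decaying solutions. Its index is zero, so $u$ is regular.
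\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sdm}]
We may assume that $c=0$. We identify $\Gamma$ with its set of initial conditions. By the isotropic neighborhood theorem, a neighborhood $U$ of $\Gamma$ is symplectomorphic to a tubular neighborhood of a point or of a coordinate circle in $\T^{2n}$. We shrink $U$ when needed. We also suppress the routine time reparametrization, common to all Hamiltonians below, which makes them smooth and periodic.

\medskip\noindent\textbf{Step 1: A generating function.} Let $\varphi$ be the time-one map of $G$. By \eqref{eq:index}, $\Gamma$ is totally degenerate. Hence $z\mapsto w=(z+\varphi(z))/2$ is a diffeomorphism near $\Gamma$. The one-form $-\omega(\varphi(z)-z,dw)$ is closed and vanishes along $\Gamma$. It is thus equal to $dF$ for a function $F$ with $F|_\Gamma=0$, and
$$
\varphi(z)-z=X_F(w).
$$
The critical set of $F$ is $\Gamma$, and $DX_F$ is nilpotent along $\Gamma$. For $s\in[0,1]$, define $\varphi_s$ and $K_s$ near $\Gamma$ by
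$$
\varphi_s\big(w-\tfrac s2X_F(w)\big)=w+\tfrac s2X_F(w),\qquad K_s\big(w+\tfrac s2X_F(w)\big)=F(w).
$$
Differentiating in $s$ shows that $\varphi_s$ is the Hamiltonian isotopy generated by $K_s$. It runs from the identity to $\varphi$. For $s>0$ the fixed point set of $\varphi_s$ is $\Gamma$, and $D\varphi_s$ is unipotent there.

The embeddings $\ell_t=\varphi_G^t\circ\varphi_t^{-1}\colon U\to V$ form a loop. For a Hamiltonian $W$ on $U$, set
$$
G^W_t=G_t+(W_t-K_t)\circ\ell_t^{-1}\quad\text{on }\ell_t(U).
$$
The loop $\ell_t$ identifies the orbits and the Floer equation of $W$ with those of $G^W$. On loops contractible in $U$, it shifts the action and the index by constants. Both constants are zero, since $\Gamma$ has zero action and zero mean index for $K$ and for $G=G^K$.

\medskip\noindent\textbf{Step 2: Positivity.} We claim that $F>0$ near $\Gamma$, away from $\Gamma$. The set $\Gamma$ is uniformly isolated for the Hamiltonians $sK_{st}$, $s\in[s_0,1]$, whose time-one maps are $\varphi_s$.

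Furthermore, $|X_{K_t}-X_F|\leq Ct|X_F|$ for small $t$. Hence the time-one map of any convex combination of $sK_{st}$ and $sF$ moves a point $z$ by $sX_F(z)+O(s^2|X_F(z)|)$. For small $s=s_0$, this vector vanishes only on $\Gamma$. Therefore, $\HF(\Gamma)$ is the local Floer homology of the $C^2$-small function $s_0F$, i.e., its local Morse cohomology.

Thus $\HF_n(\Gamma)=\Hh^0(N,N^-)$, where $(N,N^-)$ is a Conley index pair of $\Gamma$ for $-\nabla F$, with $N$ connected. Since this group is non-zero, the exit set $N^-$ is empty. All anti-gradient trajectories in $N$ then converge to $\Gamma$, which proves the claim. As a consequence, we may assume that $K_t>0$ on $\bar U\setminus\Gamma$ for all $t$.

\medskip\noindent\textbf{Step 3: Comparison Hamiltonians.} Fix tubular neighborhoods $U_1\Subset U_2\Subset U$ of $\Gamma$ and consider the shell $\Sigma=\bar U_2\setminus U_1$, with the flat complex structure. By monotonicity, there is $\eps\in(0,1)$ with the following property. A non-constant holomorphic curve which is proper in the interior of $\Sigma$ and meets the middle hypersurface of $\Sigma$ has area greater than $2\eps$.

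Let $D\subset U_1$ be a tubular neighborhood of $\Gamma$ so thin that it is displaced in $\T^{2n}$ by a Hamiltonian $\Theta$ with $|\Theta|<\eps/10$. (For a circle, this uses $n\geq2$.) Let $D'\subset D$ be a smaller closed tubular neighborhood. Pick $\eta>0$ with $K_t>\eta$ on $\bar U\setminus D'$. Let $\chi\colon\T^{2n}\to[0,\eta]$ vanish exactly on $D'$ and be equal to $\eta$ outside a compact subset of $D$.

None of these choices depends on $k$. Now take any $k$ such that $k\eta>\eps$ and $k\,e(G)<-1$. Choose $\delta\in(0,\eps/10)$ so that $0$ is the only action value of $G^{\#k}$ in $[-\delta,\delta]$. Set $I=(-\delta,b)$, where $b\in(\eps/2,\eps)$ is generic.

Fix $x\in\Gamma$. Let $q\geq0$ be supported in $D$ and positive on $D'\setminus\{x\}$, with a non-degenerate zero at $x$. For a very small $\tau>0$, set
$$
W_-=\chi+\tau q,\qquad W_+=K+2\tau q .
$$
Then $0<W_-<W_+$ on $\bar U\setminus\{x\}$.

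The point $x$ is a non-degenerate $k$-periodic orbit of action $0$ and index $n$ for both Hamiltonians. For $W_-$ this is clear. For $W_+$, the Hessian at $x$ is positive definite, so the lower semi-continuous extension of $\mu$ is at least $n$. The mean index is close to zero, so the upper semi-continuous extension is at most $n$. The difference of the two extensions is the nullity, which therefore vanishes.

Set $G_+=G^{W_+}$, extended by $G$. This is a small perturbation of $G$. Choose $G_-\leq G_+$ equal to $G^{W_-}$ on $\ell_t(U_2)$ and to $G_+$ outside $\ell_t(U)$. Finally, make all $k$-periodic orbits with action in $I$ non-degenerate by small $k$-periodic perturbations away from $x$. This can be done preserving the inequalities, the relation $G_-=G^{W_-}$ on $\ell_t(U_2)$, and the condition that $W_--\eta$ is supported in $D$.

\medskip\noindent\textbf{Step 4: A boundary on the torus.} Let $q_0\leq W_-$ be a very small Morse function on $\T^{2n}$ whose only local minimum is $q_0(x)=0$. Then $x$ is the only generator of degree $n$ for $q_0^{\#k}$, and hence a cycle. By Lemma \ref{lem:const}, continuation sends it to a cycle
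$$
\zeta=\pm x+(\text{terms of negative action})\in\CF^I_n\big(W_-^{\#k}\big).
$$
The class of $\zeta$ comes from $\HF^{(-\infty,\delta)}(W_-^{\#k})$.

We claim that $\zeta$ is a boundary. This is the usual displacement argument; cf.\ \cite{Us}. Concatenate $\Theta$ with the $k$th iterate of $\eta+s(W_--\eta)$, where $s\in[0,1]$. The fixed points and their actions do not depend on $s$, so neither does the filtered homology. By (F2), the filtered homology of $W_-^{\#k}$ is therefore $\eps/5$-interleaved with that of the constant Hamiltonian $\eta^{\#k}$, whose only action value is $-k\eta$.

It follows that every class at the level $\delta$ becomes equal, at the level $\delta+2\eps/5<b$, to a class coming from the level $-k\eta+\delta+\eps/5<-\delta$. Hence $[\zeta]=0$ in $\HF^I(W_-^{\#k})$.

\medskip\noindent\textbf{Step 5: Transfer to $V$.} Use an almost complex structure on $\T^{2n}$ which is flat on $\Sigma$, and transport it to $\ell_t(U_2)$. On $\Sigma$ we have $W_-=\eta$, and the constant orbits there have action $-k\eta\notin I$. Thus the orbits with action in $I$ avoid the shell, and Floer trajectories are holomorphic in it, in the moving frame $\ell_t$.

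Since $I$ is shorter than $2\eps$, no trajectory in this window meets the middle hypersurface of the shell, either in $\T^{2n}$ or in $V$. Consequently, $\CF^I(W_-^{\#k})$ is a direct summand of $\CF^I(G_-^{\#k})$, and $\zeta$ is a boundary in the latter complex.

By Lemma \ref{lem:const}, continuation to $G_+$ sends $\zeta$ to a boundary
$$
\zeta'=\pm x+(\text{terms of negative action})\in\CF^I_n\big(G_+^{\#k}\big).
$$
However, $\zeta'$ is not a boundary in the subcomplex for the window $(-\delta,\delta)$. Indeed, its component in the direct summand $\CF(\Gamma^k)$ is non-zero, and by \eqref{eq:index} this summand has no generators of degree $n+1$. By the exact sequence, $\HF_{n+1}^{(\delta,b)}(G^{\#k};\Q)\neq0$. The proposition now follows from (F3) and \eqref{eq:index}.
\end{proof}

\section{Prequantization bundles}\label{sec:prequant}

\subsection{The Hamiltonian model}

Let $\alpha=f\alpha_0$, where $f>0$. A closed Reeb orbit $y$ has contractible projection to $B$ exactly when it lies in one of the classes $\ff^k$. Its mean index $\hmu(y)$ and, if $y$ is non-degenerate, its index $\mu(y)$ are taken with respect to a capping in $E$, as in \cite{GS}.

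We compare $\alpha$ with $\alpha_0$ by a cut-off, in the spirit of \cite{MS}. The point of the logarithmic profile below is that the resulting Hamiltonians are at a bounded Hofer distance. Set
$$
c_0=\max|\log f|,\qquad R=10c_0+10,\qquad a_0=R-2c_0,\qquad\rho_0=e^{-R-4}.
$$
Choose a function $g(\rho)$ which is monotone on each side of $\rho=1$, locally constant for $|\log\rho|\geq R+3$, and such that
$$
g(\rho)=\rho-1-\log\rho\quad\text{for }|\log\rho|\leq R+2 .
$$
Let $\beta\in[0,1]$ be a function of $\log\rho$ with $|\beta'|\leq1$, equal to $1$ on $[-R,R]$ and to $0$ outside $(-R-2,R+2)$. Denote by $\psi_t$ the flow of $\rho$, i.e., the circle action. Define
$$
H=g-\rho+\beta\log f,\qquad G_t=\rho+H\circ\psi_{-t}=g+\beta\,\log f\circ\psi_{-t}.
$$
The flow of $G$ is $\psi_t\circ\varphi_H^t$. Furthermore, $|G-g|\leq c_0$ and $e(G)\leq-R-1<-a_0$.

\begin{Lemma}\label{lem:model}
The $k$-periodic orbits of $G$ with $|\CA|\leq a_0k$ form circles. These circles are in one-to-one correspondence with the closed Reeb orbits $y$ in the class $\ff^k$ whose period $T$ satisfies $|\log(k/T)|\leq a_0$. The correspondence is compatible with iterations, and
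$$
\CA=k\log(k/T),\qquad\Delta=2k-\hmu(y).
$$
If $y$ is isolated, then its circle is an elementary set.
\end{Lemma}

\begin{proof}
The region $|\log\rho|\geq R+2$ is invariant, and $G=g$ on it. Since $\ff$ has infinite order, the contractible orbits there are constant. Their action is at most $-k(R+1)$.

Every other orbit has the form $\psi_t\gamma(t)$, where $\gamma$ is a $k$-periodic orbit of the autonomous Hamiltonian $H$ in the class $\ff^{-k}$. The function $h=-1-H=\log\rho-\beta\log f$ is constant along $\gamma$, and
$$
\CA=\int_0^k(\rho\,\p_\rho H-H)\,dt=kh+\int_0^k\beta'\log f\,dt .
$$
If $|\CA|\leq a_0k$, then $|h|\leq R-c_0$. Hence $|\log\rho|\leq R$ along $\gamma$.

In this region $H=-1-\log r$, where $r=\rho/f$, and the flow of $r$ is the Reeb flow of $\alpha$. Thus $\gamma$ is a Reeb orbit of period $T=k/r$, traversed backwards, and $\CA=k\log r$. The converse is proved by the same calculation.

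The reversal changes the sign of the mean index, and the loop $\psi_t$ adds $2$ per period. The flow of $H$ conjugates the linearized return maps along the circle. The embeddings $\ell_t$ are obtained by composing $\psi_t$ with a chart near $\gamma$.
\end{proof}

\subsection{Calculation of the homology groups}

\begin{Lemma}\label{lem:exist}
Assume that the class $\ff^k$ contains only finitely many closed Reeb orbits with $|\log(k/T)|\leq a_0$. Then one of the corresponding sets $\Gamma$ satisfies $|\CA(\Gamma)|\leq k(c_0+1)$ and $\HF_n(\Gamma;\Q)\neq0$.
\end{Lemma}

\begin{proof}
The only $k$-periodic orbits of $g$ with $|\CA|\leq a_0k$ are the points of the Morse--Bott minimum $\{\rho=1\}$. They have zero action. Let $I=(-a,a)$, where $a\in(kc_0,k(c_0+1))$ is generic. The windows $I\pm kc_0$ both contain $0$. Hence the natural map
$$
\HF_n^{I-kc_0}\big(g^{\#k};\Q\big)\to\HF_n^{I+kc_0}\big(g^{\#k};\Q\big)
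$$
is an isomorphism between two copies of $\Hh^0(M;\Q)$; see \cite{Poz}. By (F2), it factors through $\HF^I_n(G^{\#k};\Q)$. It remains to apply (F3).
\end{proof}

\begin{Lemma}\label{lem:nondeg}
Let $\Gamma$ correspond to a non-degenerate Reeb orbit $y$ in the class $\ff$. Then $\HF(\Gamma;\Lambda)$ is non-zero, free abelian and concentrated in one degree. This degree differs from $-\mu(y)$ by a constant independent of $y$.
\end{Lemma}

\begin{proof}
The circle $\Gamma$ is Morse--Bott non-degenerate. It splits into two orbits of consecutive indices, connected by two Floer trajectories; see \cite{CFHW}. The two trajectories together sweep out the simple Reeb orbit underlying $y$. The class $w\in\pi_1(M)$ of this orbit has infinite order, because one of its powers is $\ff$.

Thus, up to a unit, the local complex is $\Lambda\to\Lambda$, given by multiplication by $1\pm w^{\pm1}$. This map is injective. Its cokernel is a free abelian group with one generator for each coset of $\langle w\rangle$.
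\end{proof}

\section{Contact Conley conjecture}\label{sec:CCC}

\subsection{Reeb flows}

Call a closed Reeb orbit with contractible projection to $B$ \emph{primitive} if it is not a proper iterate of another such orbit. Every closed orbit with contractible projection is an iterate of a unique primitive one. Distinct primitive orbits have distinct images, so $P_\alpha(T)$ is the number of primitive orbits of period at most $T$. When $\pi_1(B)$ is torsion free, primitive orbits are simple.

\begin{Theorem}[Contact Conley conjecture with growth]\label{thm:main}
Let $M$ be a prequantization bundle over a closed symplectically aspherical manifold. Let $\alpha$ be any contact form supporting the standard co-oriented contact structure on $M$.
\begin{itemize}
\item[(i)] There is $\kappa>0$ such that $P_\alpha(T)\geq\kappa\,T^{3/2}/\log T$ for all large $T$.
\item[(ii)] If the class $\ff$ contains only finitely many closed Reeb orbits, then for every large prime $p$ the class $\ff^p$ contains a primitive orbit.
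\end{itemize}
\end{Theorem}

\begin{Theorem}[Quadratic growth]\label{thm:quad}
In the same setting, assume that the closed Reeb orbits in the class $\ff$ are non-degenerate. Assume also that any two of them with equal mean indices have Conley--Zehnder indices of the same parity. Then there are $\kappa,C>0$ such that, for every large prime $p$, the class $\ff^p$ contains at least $\kappa p$ primitive orbits of period at most $Cp$, with pairwise distinct mean indices. In particular,
$$
\liminf_{T\to\infty}P_\alpha(T)\frac{\log T}{T^2}>0 .
$$
\end{Theorem}

We first relate these statements to earlier ones. Theorem \ref{thm:main} contains \cite[Thm.\ 6.5]{GS} and removes its hypotheses on torsion and on SDMs. Infinitude for degenerate forms appears in \cite{GGM15,GGM18}, under stronger topological assumptions and relying on contact homology. For non-degenerate forms, the torsion hypothesis was recently removed by Xie \cite{Xi}. None of these results gives more than $T/\log T$ orbits.

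The parity condition in Theorem \ref{thm:quad} is automatic in dimension three, where a non-degenerate orbit has even index exactly when its mean index is an even integer. It holds in every dimension if the orbits in the class $\ff$ are hyperbolic, for then $\mu=\hmu$. It is also $C^\infty$-generic, since a small local perturbation of a non-hyperbolic orbit either makes it hyperbolic or changes its mean index.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $G$ be the Hamiltonian from Section \ref{sec:prequant}.

(i) A primitive orbit has at most one iterate in a given class $\ff^k$. Hence we may assume that every such class, $k\geq1$, contains only finitely many orbits of bounded period. Otherwise $P_\alpha(T)=\infty$ for large $T$. Then all the circles in Lemma \ref{lem:model} are elementary.

Lemma \ref{lem:exist} with $k=1$ gives a set $\Gamma$ with $\HF_n(\Gamma;\Q)\neq0$. If $\Delta(\Gamma)\neq0$, set $k_0=1$. Otherwise $\Gamma$ is an SDM, and we replace it by the set $\Gamma'$ from Proposition \ref{prop:sdm}, for some large period $k_0$. In both cases we have an elementary set of $G^{\#k_0}$ with non-zero rational local homology, non-zero mean index and $|\CA|\leq k_0(c_0+2)$.

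Rescale time so that $G^{\#k_0}$ is one-periodic, and apply Proposition \ref{prop:growth} to it with a small $\eps$. For large $K$, we obtain at least $\eta K/(3\log K)$ primes $p\in[K,2K]$ with the following property. The class $\ff^{k_0p}$ contains more than $\kappa\sqrt K$ closed Reeb orbits with $|\log(k_0p/T)|\leq a_0$. Only a bounded number of them are $p$th iterates of orbits in the class $\ff^{k_0}$, and we discard those.

Let $y$ be a remaining orbit. Write $y=w^i$, where $w$ is primitive and lies in the class $\ff^s$. Then $si=k_0p$ and $p\nmid i$, so $p$ divides $s$. For $p>k_0$, it is the largest prime factor of $s$. Hence $w$ determines $p$ and $y$. Therefore,
$$
P_\alpha\big(2e^{a_0}k_0K\big)\geq\frac{\eta K}{3\log K}\big(\kappa\sqrt K-O(1)\big),
$$
which proves (i).

(ii) Suppose that $p$ is a large prime and $\ff^p$ contains no primitive orbit. Then every orbit in this class is the $p$th iterate of one of the finitely many orbits in the class $\ff$. By Lemma \ref{lem:exist}, $\HF_n(\Gamma^p;\Q)\neq0$ for one of the corresponding sets $\Gamma$, with $|\CA(\Gamma)|\leq c_0+1$.

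By \eqref{eq:index}, $0\leq p\Delta(\Gamma)\leq2n$. Since $p$ is large, $\Delta(\Gamma)=0$. Then $\Gamma^p$ is totally degenerate, and so is $\Gamma$ because $p$ is admissible. By Lemma \ref{lem:local}, $\Gamma$ is an SDM.

Proposition \ref{prop:sdm} now yields a $p$-periodic orbit with $1\leq\Delta\leq2n+1$. This orbit is also a $p$th iterate, so its mean index is either zero or at least a fixed multiple of $p$ in absolute value. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quad}]
By non-degeneracy, the class $\ff$ contains finitely many orbits of bounded period. The set $\Gamma$ from Lemma \ref{lem:exist}, with $k=1$, is not totally degenerate. Hence $\Delta(\Gamma)>0$ by \eqref{eq:index}.

Apply Proposition \ref{prop:linear} with $G_0=g$, $c=c_0+1$ and $a=2c_0+3$. Its hypothesis (iii) follows from Lemmas \ref{lem:model} and \ref{lem:nondeg} and the parity condition. We obtain at least $\kappa p$ orbits in the class $\ff^p$ with distinct mean indices and with $|\log(p/T)|\leq a_0$.

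Those which are not primitive are $p$th iterates of orbits in the class $\ff$ of bounded period, so their number is bounded. The growth estimate follows since $\sum_{p\leq K}p\sim K^2/(2\log K)$.
\end{proof}

\subsection{Hamiltonian diffeomorphisms}

For a Hamiltonian diffeomorphism $\varphi$, let $P_\varphi(T)$ be the number of periodic orbits (not points) of minimal period at most $T$.

\begin{Theorem}\label{thm:ham}
Let $\varphi$ be any Hamiltonian diffeomorphism of a closed symplectically aspherical manifold of positive dimension. Then there is $\kappa>0$ such that, for all large $T$,
$$
P_\varphi(T)\geq\kappa\,T^{3/2}/\log T .
$$
Assume in addition that the contractible fixed points are non-degenerate, and that any two with equal mean indices have Conley--Zehnder indices of the same parity. Then $T^{3/2}$ can be replaced by $T^2$.
\end{Theorem}

\begin{proof}
We may assume that the manifold is connected and that $P_\varphi(T)<\infty$ for all $T$. Then every periodic orbit of a generating Hamiltonian $G$ is an elementary set. Since $\HF_n(G;\Q)=\Q$, some one-periodic orbit has non-zero local homology in degree $n$. Either its mean index is positive, or Proposition \ref{prop:sdm} applies. Hence Proposition \ref{prop:growth} applies to $G^{\#k_0}$ for some $k_0$.

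Distinct pairs $(\CA,\Delta)$ of a given period come from distinct orbits of $\varphi$. After a bounded number of $p$th iterates is discarded, the remaining orbits have minimal period dividing $k_0p$ and divisible by $p$. We conclude as in the proof of Theorem \ref{thm:main}(i).

Under the additional assumption, the mean index of the first orbit is positive by \eqref{eq:index}. The second bound then follows from Proposition \ref{prop:linear} with $G_0=0$ and large $c$ and $a$.
\end{proof}

\begin{Remark}\label{rmk:limit}
We do not know whether the exponent $2$ holds without the parity condition. The loss occurs in Step 4 of the proof of Proposition \ref{prop:growth}. The class forced by a prime $p$ is only known to exist over $\F_p$, and its degree is only known up to $O(D)$. We cannot exclude that the classes forced by all the primes in an interval of length about $D$ are carried by the same few orbits, through torsion in the integral homology. This is why the argument bounds $D^2$, rather than $D$, from below by a multiple of $K$.
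\end{Remark}

\end{document}
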